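\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{question}[thm]{Question}
\DeclareMathOperator{\Prob}{{\bf P}}
\DeclareMathOperator{\E}{{\bf E}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Stab}{Stab}
\newcommand{\Mod}{{\rm Mod}}
\newcommand{\WP}{{\rm WP}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Hy}{\mathbb H^3}
\newcommand{\Su}{\mathcal S}
\newcommand{\C}{\mathcal C}
\newcommand{\Pa}{\mathcal P}
\newcommand{\T}{\mathcal T}
\newcommand{\TT}{\overline{\mathcal T}}
\newcommand{\U}{\mathcal U}
\newcommand{\Ec}{\mathcal E}
\newcommand{\bn}{\mathbf n}
\newcommand{\bj}{\mathbf j}
\newcommand{\bp}{\mathbf p}
\newcommand{\ba}{\mathbf a}
\newcommand{\e}{\varepsilon}

\title{Drift spectra of mapping class groups\\ and volumes of random mapping tori}
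\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a closed surface and an integer $m\ge4$. A non-elementary simple random walk on the mapping class group with at most $m$ generators produces mapping tori whose hyperbolic volumes grow at a linear rate. We prove that the set of all these rates is well ordered, of order type $\omega^\omega$. This is a J{\o}rgensen--Thurston theorem for random $3$-manifolds.

The drifts in the Weil--Petersson metric and in the pants graph also form well-ordered sets, while those in the Teichm\"uller metric and in word metrics form discrete sets. In each of these metrics the drift is comparable to the joint minimal displacement of the generators.
\end{abstract}

\section{Introduction}

Let $\Su$ be a closed orientable surface of genus at least two, with mapping class group $\Mod$. Call a finite set $U\subset\Mod$ {\bf non-elementary} if $\langle U\rangle$ contains a pseudo-Anosov element and is not virtually cyclic. Write $\U_m$ for the collection of symmetric non-elementary sets with at most $m$ elements. Each $U\in\U_m$ defines a random walk $w_n=g_1\cdots g_n$, whose steps are independent and have the uniform law $\mu_U$ on $U$.

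When $\Mod$ acts isometrically on a space $X$, the {\bf drift} and the {\bf joint minimal displacement} of $U$ are
\[
\ell_X(U):=\lim_{n\to\infty}\frac1n\E d_X(x,w_nx),
\qquad
L_X(U):=\inf_{x\in X}\max_{u\in U}d_X(x,ux).
\]
The set $\{\ell_X(U):U\in\U_m\}$ is the {\bf drift spectrum} of $X$.

Fujiwara and Tanaka \cite{FT} proved that $\ell_\C(U)\ge\kappa(\Su,m)L_\C(U)$ for the curve graph $\C$, and deduced that its drift spectrum has a gap at zero. For a Cayley graph of a hyperbolic group, the corresponding inequality and local finiteness show that the whole spectrum is discrete. Without local finiteness, such an inequality says little about the spectrum beyond its first gap. In this paper we describe the whole spectrum for several natural geometries of $\Mod$.

\subsection{Main results}

For a pseudo-Anosov element $g$, let $\vol(g)$ be the volume of its hyperbolic mapping torus $M_g$. For other elements put $\vol(g):=0$. The {\bf volume rate} of $U$ is the almost sure limit
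\[
v(U):=\lim_{n\to\infty}\frac1n\vol(w_n).
\]
Its existence was proved by Viaggi \cite{V} for generating sets of $\Mod$, in answer to a conjecture of Dunfield and Thurston. Proposition \ref{prop.conv} gives another proof, valid for all $U\in\U_m$.

\begin{thm}[Theorems \ref{thm.wo} and \ref{thm.type}]\label{thm.A}
For every $m\ge4$, the set $\{v(U):U\in\U_m\}$ is a well-ordered subset of $(0,\infty)$, of order type $\omega^\omega$.
\end{thm}

Thus there is a least volume rate, and a gap immediately above every rate. The rates nevertheless accumulate from below, to every finite order. The proof also shows where the accumulation comes from: it is caused by inserting high powers of Dehn twists into the generators.

Let $\Pa$ be the pants graph, and $\TT$ the completion of the Teichm\"uller space $\T$ in the Weil--Petersson metric.

\begin{thm}[Theorem \ref{thm.wo}]\label{thm.B}
For every $m$, the drift spectra of $\TT$ and of $\Pa$ are well ordered, of order type at most $\omega^\omega$.
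\end{thm}

The model for these statements is the theorem of J{\o}rgensen and Thurston that the volumes of hyperbolic $3$-manifolds form a set of order type $\omega^\omega$ \cite{Th}. Brock and Minsky announced the analogue for the extended Weil--Petersson length spectrum of moduli space; see the introduction of \cite{BB2}. Fujiwara and Sela \cite{FS} proved that the growth rates of a hyperbolic group are well ordered.

Theorem \ref{thm.A} is not a formal consequence of the J{\o}rgensen--Thurston theorem. A volume rate is a limit of averages over manifolds of unbounded volume, and such limits do not preserve well-ordering.

\subsection{The general inequality}

The first step is to extend the inequality of \cite{FT} from the curve graph to spaces that are not hyperbolic. In these spaces $L_X(U)$ can be arbitrarily large while $L_\C(U)$ stays bounded.

\begin{thm}[Theorem \ref{thm.ineq}]\label{thm.C}
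Let $X$ be $\TT$, $\Pa$, a Cayley graph of $\Mod$, or $\T$ with the Teichm\"uller metric. There is $\kappa=\kappa(\Su,X,m)>0$ such that, for all $U\in\U_m$,
\[
\kappa L_X(U)\le\ell_X(U)\le L_X(U).
\]
\end{thm}

\begin{cor}[Corollary \ref{cor.discrete}]
For the Teichm\"uller metric and for word metrics, only finitely many conjugacy classes of sets in $\U_m$ have drift below any given bound. In particular, these drift spectra are closed and discrete.
\end{cor}

This is a random walk version of the finiteness theorem for pseudo-Anosov stretch factors \cite{AY,I}. A properness theorem of the same kind for actions of a surface group on the hyperbolic plane was proved in \cite{AGG}.

We do not determine the order structure of the spectrum of the curve graph itself, nor the exact order type in Theorem \ref{thm.B}. See Question \ref{q}.

\subsection{Key ideas in the proofs}

By Theorem \ref{thm.C}, a bound on the rate bounds the displacement of $U$ in $\Pa$. Up to conjugation, $U$ then belongs to one of finitely many families $U(\bn)$, where $\bn\in\Z^k$ lists exponents of Dehn twists.

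We prove that if $\bn$ tends to infinity generically in an affine sublattice $A\subset\Z^k$, then the rate of $U(\bn)$ tends to its \emph{supremum} over $A$. This excludes decreasing sequences. For a single word in the generators, the corresponding statement for volume follows from Dehn filling, once parallel twists have been merged. For distances it follows from a normal form argument.

To pass from words to rates we need convergence in $n$ that is uniform in $\bn$. The generators have unbounded Teichm\"uller displacement, so the gluing along thick segments used in \cite{V} is not available. Instead we show that the mixed second derivative of the renormalized volume decays exponentially in the curve graph distance, \emph{in the Weil--Petersson norm} and with no hypothesis on injectivity radii. The method is that of geometric inflexibility \cite{Mc,HK,BB1}. The estimate gives $\E\vol(w_n)=nv(U)+O(1)$. This bounded error is what allows us to prove strict inequalities between rates, and so to find the order type.

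\medskip
Section \ref{sec.pre} collects facts about projections and about walks on the curve graph. Theorem \ref{thm.C} is proved in Section \ref{sec.ineq}. Section \ref{sec.twist} treats families of Dehn twists, Section \ref{sec.vol} the renormalized volume, and Section \ref{sec.conv} uniform convergence. The main theorems are proved in Section \ref{sec.main}.

\section{Preliminaries}\label{sec.pre}

The letters $c$ and $C$ denote positive constants that may change from line to line. Unless more is said, they depend only on $\Su$, $X$ and $m$. Two curves are called disjoint if their intersection number is zero, so they may be equal.

\subsection{Subsurface projections}

The curve graph $\C$ is $\delta$-hyperbolic, and we write $(y,z)_o$ for its Gromov product. An element is pseudo-Anosov exactly when its stable translation length on $\C$ is positive, and that length is then at least $c$ \cite{MM1}. The spaces $\TT$ and $\Pa$ are equivariantly quasi-isometric \cite{Br}.

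Each space $X$ in Theorem \ref{thm.C} is hierarchically hyperbolic \cite{MM2,Br,Ra,Du,BHS}. We use the following consequences. There is an invariant family of subsurfaces $Y$, including $\Su$, with equivariant coarse projections from $X$ to hyperbolic spaces $\C(Y)$. Write $d_Y(x,y)$ for the distance between the projections of $x$ and $y$. The projection $\pi$ to $\C(\Su)=\C$ is coarsely Lipschitz and coarsely onto. Put $[t]_K:=t$ if $t\ge K$, and $[t]_K:=0$ otherwise. There is a constant $E$ with these properties.
\begin{enumerate}[(H1)]
\item For each $K\ge E$, the numbers $d_X(x,y)$ and $\sum_Y[d_Y(x,y)]_K$ agree up to multiplicative and additive constants depending on $K$.
\item If $Y\ne\Su$ and $d_Y(x,y)>E$, then every geodesic from $\pi(x)$ to $\pi(y)$ passes within $E$ of $\partial Y$.
\item For every point $z$ on such a geodesic there is $p\in X$ with $d_\C(\pi(p),z)\le E$ such that $d_Y(x,p)$ and $d_Y(p,y)$ are at most $d_Y(x,y)+E$ for all $Y$.
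\end{enumerate}
In (H3), $p$ is a point on a hierarchy path.

\subsection{Random walks on the curve graph}

The next statement combines the Schottky sets of \cite[Proposition 5.4 and Lemma 8.4]{FT} with the pivotal time estimates of \cite[Propositions 4.5 and 4.10]{G}. The metric is rescaled as in the proof of \cite[Theorem 7.2]{FT}, and $\sigma$ is the convolution square of the uniform measure on the Schottky set.

\begin{prop}[\cite{FT,G}]\label{prop.FT}
There are $q\ge1$ and $\kappa_0>0$, depending only on $\Su$, with the following property. Let $W\ni1$ be a finite symmetric non-elementary set. Then $L_\C(W)\ge\kappa_0$. Moreover, there are $o\in\C$ and a probability measure $\sigma$ on $W^q$ such that, for all $z_0,\dots,z_k\in\Mod$ and independent $s_1,\dots,s_k$ of law $\sigma$,
\[
\Prob\big(d_\C(o,z_0s_1z_1\cdots s_kz_ko)\le\kappa_0kL_\C(W)\big)\le e^{-\kappa_0k}.
\]
\end{prop}

For $U\in\U_m$ put $\lambda:=L_\C(U)+1$.

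\begin{lemma}\label{lem.ac}
For all $U\in\U_m$, $y,z\in\C$ and $n\ge0$,
\[
\Prob\big(d_\C(y,w_nz)\le c\lambda n\big)\le Ce^{-cn}.
\]
\end{lemma}

\begin{proof}
Let $W$ consist of the products of two elements of $U$. It contains $1$ and generates a subgroup of index at most two in $\langle U\rangle$. Suppose that $W$ moves a point $p$ by at most $r$, and fix $u_0\in U$. Each $u\in U$ sends the endpoints of $[p,u_0p]$ to within $r$ of the same endpoints in reverse order. It therefore moves the midpoint by at most $C(r+1)$. Together with $L_\C(W)\ge\kappa_0$, this gives $L_\C(W)\ge c\lambda$.

We have $\mu_U^{*2q}\ge m^{-2q}\sigma$. So each block of $2q$ steps may be drawn from $\sigma$ with probability $m^{-2q}$, independently of the other blocks. Outside an event of probability $Ce^{-cn}$, at least $cn$ blocks are drawn in this way. Condition on all other steps and apply Proposition \ref{prop.FT}. The points $y$ and $z$ lie within a bounded distance of the orbit $\Mod\cdot o$, so they can be absorbed into $z_0$ and $z_k$.
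\end{proof}

\begin{lemma}\label{lem.gp}
For all $B,\e>0$ there is $R=R(\Su,m,B,\e)$ such that the following holds. If $U\in\U_m$ moves $o\in\C$ by at most $B\lambda$, then $\Prob((y,w_no)_o>R\lambda)\le\e$ for all $y\in\C$ and $n\ge0$.
\end{lemma}

\begin{proof}
Divide the metric by $\lambda$, and allow constants to depend on $B$. Let $J$ be large and put $R:=BJ$. With probability $1-O(e^{-cJ})$ we have $d(o,w_jo)\ge cj$ for all $j\ge J$, and so $(w_jo,w_{j+1}o)_o\ge cj-B$. Summing in a visual metric gives $(w_Jo,w_no)_o\ge t:=cJ-C$ for all $n\ge J$.

Suppose also that $(y,w_no)_o>R$. Then $n>J$, and $[o,w_Jo]$ passes within $C$ of the point $z\in[o,y]$ at distance $t$ from $o$. A geodesic lies within $C\log J$ of any path of $J$ bounded steps with the same endpoints. Hence $d(w_io,z)\le C\log J$ for some $i\le J$, and necessarily $i\ge cJ$. By Lemma \ref{lem.ac} this has probability $O(e^{-cJ})$.
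\end{proof}

\section{The drift and the joint minimal displacement}\label{sec.ineq}

\begin{thm}\label{thm.ineq}
For each $X$ in Theorem \ref{thm.C} and all $U\in\U_m$, we have $\ell_X(U)\ge c$ and $cL_X(U)\le\ell_X(U)\le L_X(U)$.
\end{thm}

\begin{proof}
The upper bound is the triangle inequality. Write $\ell=\ell_X(U)$. Since $\pi$ is coarsely Lipschitz, Lemma \ref{lem.ac} gives $\ell\ge c\lambda\ge c$.

Fix $x\in X$ such that $U$ moves $o:=\pi(x)$ by at most $B\lambda$, where $B=B(\Su,X)$. Put $\e:=1/(10m)$ and take $R$ from Lemma \ref{lem.gp}. Let $r:=C_1\lambda$, where $C_1$ is large in terms of $R$, $B$, $E$ and $\delta$. For $z\in\C$ define
\[
\Sigma_z(x_1,x_2):=\sum_{Y\ne\Su,\ d_\C(z,\partial Y)\le r}[d_Y(x_1,x_2)]_E.
\]

\emph{Step 1. There are $g,h\in\Mod$ with $(go,ho)_o\le R\lambda$ and $\Sigma_o(ugx,hx)\le C\ell$ for all $u\in U\cup\{1\}$.}

Call a time $a$ isolated if $d_\C(w_ao,w_jo)>2r+1$ for all $j\ge a+J$. By Lemma \ref{lem.ac} there is a constant $J$ such that each time is isolated with probability at least $1-\e/2$. A given $\partial Y$ lies within $r$ of $w_ao$ for at most $J$ isolated times $a$. Hence (H1) gives, for all large $n$,
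\[
\E\sum_{a\le n,\ a\text{ isolated}}\Sigma_{w_ao}(x,w_nx)\le CJ\big(\E d_X(x,w_nx)+1\big)\le C\ell n.
\]
Since $\mu_U$ is symmetric, $\Sigma_{w_ao}(x,w_nx)$ has the same law as $\Sigma_o(gx,hx)$, where $g$ and $h$ are independent with laws $\mu_U^{*a}$ and $\mu_U^{*(n-a)}$. Choose $a$ uniformly in $\{0,\dots,n\}$. By Markov's inequality there is a constant $C$ such that $\Sigma_o(gx,hx)>C\ell$ has probability at most $\e$.

Apply the same bound with $n+1$ in place of $n$. It shows that, for an independent $u$ of law $\mu_U$, the event $\Sigma_o(ugx,hx)>C\ell$ has probability at most $2\e$. So the probability that it occurs for some $u\in U$ is at most $2m\e$. Finally, $(go,ho)_o>R\lambda$ has probability at most $\e$. As $(2m+2)\e<1$, a suitable pair exists.

\emph{Step 2. A point that moves little.} Apply (H3) to $gx$, $hx$ and a point of $[go,ho]$ closest to $o$. We obtain $p\in X$ with $d_\C(\pi(p),o)\le R\lambda+C$. Let $u\in U$. A geodesic from $\pi(p)$ to $\pi(up)$ stays within $(R+B)\lambda+C$ of $o$. By (H2) and the choice of $C_1$, every $Y\ne\Su$ with $d_Y(p,up)>E$ has both $\partial Y$ and $u^{-1}\partial Y$ within $r$ of $o$.

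The triangle inequality through $hx$ and $ugx$ gives
\[
d_Y(p,up)\le d_Y(gx,hx)+d_Y(hx,ugx)+d_{u^{-1}Y}(gx,hx)+2E.
\]
If the left side is at least $6E$, the largest of the three terms on the right is at least $E$, and at least one sixth of the left side. Therefore (H1), with threshold $6E$, yields
\[
d_X(p,up)\le C\big(\lambda+\Sigma_o(gx,hx)+\Sigma_o(ugx,hx)\big)\le C\ell.\qedhere
\]
\end{proof}

\begin{cor}\label{cor.discrete}
Let $X$ be a Cayley graph, or $\T$ with the Teichm\"uller metric. For each $R$, only finitely many conjugacy classes of sets $U\in\U_m$ satisfy $\ell_X(U)\le R$.
\end{cor}

\begin{proof}
Such a set moves some $x\in X$ by at most $R':=CR+1$. For a Cayley graph this suffices.

In $\T$, each $u\in U$ changes the hyperbolic length of a curve on $x$ by a factor of at most $e^{2R'}$. Let $k$ exceed the number of curves in a pants decomposition. If a curve $\gamma$ were sufficiently short in terms of $R'$ and $k$, then $(U\cup\{1\})^k\gamma$ would be a multicurve, by the collar lemma. The increasing sets $(U\cup\{1\})^j\gamma$ would then stabilize at an invariant multicurve, which is impossible. So $x$ is uniformly thick. Mumford compactness and proper discontinuity finish the proof.
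\end{proof}

\section{Families of Dehn twists}\label{sec.twist}

In this section $X$ is $\TT$ or $\Pa$, and $x\in X$ is fixed. The space $X$ is geodesic, the quotient $X/\Mod$ is compact, and orbits are discrete. The stabilizer of a point contains, with finite index, the group generated by the Dehn twists about a multicurve. For $\TT$ see \cite{Wo}.

An {\bf affine lattice} is a non-empty intersection $A$ of $\Z^k$ with a rational affine subspace. A sequence $\bn_i\in A$ is {\bf generic} in $A$ if $|\varphi(\bn_i)|\to\infty$ for every non-constant affine function $\varphi:A\to\Z$. An {\bf $A$-word} is a map $w:A\to\Mod$ of the form
\begin{equation}\label{eq.word}
w(\bn)=T_{\gamma_1}^{\varphi_1(\bn)}\cdots T_{\gamma_r}^{\varphi_r(\bn)}h,
\end{equation}
where the $T_{\gamma_l}$ are Dehn twists, the $\varphi_l:A\to\Z$ are affine, and $h\in\Mod$. Since $hT_\gamma=T_{h\gamma}h$, the $A$-words form a group. Each twist fixes a point of $X$, so $d_X(x,w(\bn)x)$ is bounded in $\bn$. If $A=\Z^r$ and the $\varphi_l$ are the coordinates, we call the image of $w$ a {\bf twist set}.

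\subsection{Sets with bounded orbits}

The second part of the following lemma is in the spirit of Wolpert's description of limits of Weil--Petersson geodesics \cite{Wo}.

\begin{lemma}\label{lem.sets}
\begin{enumerate}[(i)]
\item For each $B$, the set $\{g:d_X(x,gx)\le B\}$ is contained in a finite union of twist sets.
\item If $d_X(x,g_ix)\to B$, then some twist set contains $g_i$ for infinitely many $i$, and all its elements $g$ satisfy $d_X(x,gx)\le B$.
\end{enumerate}
\end{lemma}

\begin{proof}
A finite product of double cosets of point stabilizers is a finite union of twist sets.

For (i) we may take $X=\Pa$. Fix representatives $P_j$ of the finitely many orbits of vertices. There are finitely many orbits of oriented edges. So the elements $b$ for which $bP_l$ is adjacent to $P_j$ form finitely many double cosets $\Stab(P_j)b\Stab(P_l)$. Following a path of bounded length proves (i).

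For (ii), let $c_i:[0,1]\to X$ be constant speed geodesics from $x$ to $g_ix$. Along a subsequence, their images in $X/\Mod$ converge uniformly. Lift the value of the limit at time $t$ to a point $z_t$, with $z_0=z_1=x$. Choose $\rho_t>0$ such that $d(z_t,gz_t)<\rho_t$ implies $gz_t=z_t$. By compactness (Cousin's lemma), there is a partition $0=t_0<\dots<t_s=1$ in which every interval has an endpoint $t$ such that its length is less than $\rho_t/(2B+2)$.

Choose $a_{j,i}\in\Mod$ with $d(a_{j,i}z_{t_j},c_i(t_j))\to0$ as $i\to\infty$, with $a_{0,i}=1$ and $a_{s,i}=g_i$. Put $b_{j,i}:=a_{j,i}^{-1}a_{j+1,i}$. Then
\[
d(z_{t_j},b_{j,i}z_{t_{j+1}})\le B(t_{j+1}-t_j)+o(1).
\]
For large $i$ the right side is less than $\rho_t/2$, where $t$ is $t_j$ or $t_{j+1}$. Hence, for large $i$ and $i'$, either $b_{j,i}b_{j,i'}^{-1}$ fixes $z_{t_j}$ or $b_{j,i}^{-1}b_{j,i'}$ fixes $z_{t_{j+1}}$.

So the $b_{j,i}$ eventually lie in a single double coset of these two stabilizers. On it the function $b\mapsto d(z_{t_j},bz_{t_{j+1}})$ is constant, hence at most $B(t_{j+1}-t_j)$. The product of these double cosets contains $g_i$ for all large $i$ in the subsequence, and its elements move $x$ by at most $B$.
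\end{proof}

\subsection{Monotonicity of distance}

A sequence of curves $(\gamma_l)$ is {\bf reduced} if, whenever $\gamma_a=\gamma_b$ with $a<b$, some $\gamma_l$ with $a<l<b$ intersects $\gamma_a$. The next lemma is the usual ping-pong for high powers of twists; compare \cite{Ko}.

\begin{lemma}\label{lem.pp}
Let $\gamma_1,\dots,\gamma_r$ be reduced, with $r\ge1$. As $\min_l|e_l|\to\infty$, the element $w=T_{\gamma_1}^{e_1}\cdots T_{\gamma_r}^{e_r}$ leaves every finite subset of $\Mod$.
\end{lemma}

\begin{proof}
Fix a marking $y$. We show by induction on $r$ that the annular projection distance $d_{\gamma_1}(y,wy)$ tends to infinity. Let $\gamma_l$ be the first curve that intersects $\gamma_1$, and let $w'$ be the part of $w$ starting with $T_{\gamma_l}^{e_l}$. If there is no such curve, put $w':=1$.

In the first case $d_{\gamma_l}(y,w'y)\to\infty$ by induction, and Behrstock's inequality \cite{Be} shows that $d_{\gamma_1}(y,w'y)$ is bounded. In the second case this is trivial. The twists between $T_{\gamma_1}^{e_1}$ and $w'$ are about curves disjoint from $\gamma_1$ and different from it. They change the projection to $\gamma_1$ by a bounded amount. Thus $d_{\gamma_1}(y,wy)\ge|e_1|-O(1)$.
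\end{proof}

\begin{prop}\label{prop.dist}
Let $w$ be an $A$-word, and let $\bn_i$ be generic in $A$. Then
\[
d_X(x,w(\bn_i)x)\longrightarrow\sup_{\bj\in A}d_X(x,w(\bj)x).
\]
\end{prop}

\begin{proof}
Pass to a subsequence along which the left side tends to its lower limit $B$. By Lemma \ref{lem.sets}, we may assume that $w(\bn_i)=f(\bp_i)$, where $f:\Z^s\to\Mod$ parametrizes a twist set whose elements move $x$ by at most $B$. It suffices to show that $w(A)\subset f(\Z^s)$.

Write $w(\bn)^{-1}f(\bp)$ in the form \eqref{eq.word}. Each exponent is $\varphi(\bn)+\sum_{l\in I}p_l$, with $\varphi$ affine, and different twists have disjoint sets $I$. We simplify the expression by two moves, both of which preserve this description and reduce the number of twists.
\begin{itemize}
\item If an exponent is equal to a constant $e$ along a subsequence of $(\bn_i,\bp_i)$, pass to that subsequence. Record the equation $\varphi(\bn)+\sum_{l\in I}p_l=e$, and move the constant twist to the right, into $h$.
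\item If the sequence of curves is not reduced, commute two twists about the same curve together and add their exponents.
\end{itemize}
When neither move applies, the sequence of curves is reduced and all exponents tend to infinity in absolute value. The expression equals $1$ at each remaining $(\bn_i,\bp_i)$. By Lemma \ref{lem.pp}, no twist is left, and $h=1$.

It follows that $w(\bn)=f(\bp)$ for \emph{every} solution $(\bn,\bp)$ of the recorded equations. An equation with $I=\emptyset$ holds on all of $A$, because $\bn_i$ is generic. The other equations involve disjoint non-empty sets of variables $p_l$, all with coefficient one. So they have an integer solution $\bp$ for each $\bn\in A$.
\end{proof}

\subsection{Monotonicity of volume}

Given an expression \eqref{eq.word} with $r\ge1$, extend its curves to a bi-infinite sequence by $\gamma_{l+r}:=h\gamma_l$. Realize $M_h$ as the quotient of $\Su\times\R$ by $(p,t)\mapsto(hp,t+r)$. Let $N$ be the exterior in $M_h$ of the link formed by the curves $\gamma_l\times\{l\}$. As observed by Stallings \cite{St}, $M_{w(\bn)}$ is obtained from $N$ by Dehn filling. The slopes are $1/\varphi_l(\bn)$ in the surface framing, up to a sign convention.

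Criteria similar to the following one appear in \cite{CRY,HKK}. Drilling level curves is also central to \cite{LMST}.

\begin{lemma}\label{lem.link}
Suppose that $(\gamma_l)_{l\in\Z}$ is reduced, and that no $h$-periodic curve is disjoint from all the $\gamma_l$. Suppose also that some $w(\bn)$ is pseudo-Anosov. Then $N$ is hyperbolic.
\end{lemma}

\begin{proof}
The link components are essential in the irreducible manifold $M_h$, so $N$ is irreducible. It is not Seifert fibered, since it has a hyperbolic filling. By Thurston's hyperbolization theorem, it remains to show that every incompressible torus $F\subset N$ is peripheral.

The level surfaces $(\Su\setminus\gamma_l)\times\{l\}$ are incompressible, and they cut $N$ into products $\Su\times[l,l+1]$. Isotope $F$ to meet them minimally. Then $F$ is cut into $\pi_1$-injective annuli. Each annulus either crosses its product or returns to the level $l$ where it started. A returning annulus is parallel to an annulus in $\Su\times\{l\}$ \cite{Wa}, and by minimality that annulus contains $\gamma_l$.

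Lift $F$ to $\Su\times\R$. All the intersection curves on one lift represent the same curve $\beta$ of $\Su$, and $\beta$ is disjoint from $\gamma_l$ whenever the lift meets level $l$. If no annulus returns, then $\beta$ is $h$-periodic and disjoint from every $\gamma_l$. This is excluded.

So there are returning annuli. Consider two consecutive ones, with boundaries at levels $a\le b$. Then $\gamma_a=\beta=\gamma_b$, and $\beta$ is disjoint from the curves in between. Since the sequence is reduced, $a=b$. Thus all the annuli return to a single level $l$. Consequently $F$ is homotopic in $N$ into a solid torus with core $\gamma_l$, and so it is peripheral.
\end{proof}

\begin{prop}\label{prop.fill}
Let $w$ be an $A$-word and let $\bn_i$ be generic in $A$. If every $w(\bn_i)$ is pseudo-Anosov, then
\[
\vol(w(\bn_i))\longrightarrow\sup_{\bj\in A}\vol(w(\bj)).
\]
\end{prop}

\begin{proof}
Among all $A$-words that are pointwise conjugate to $w$, choose an expression \eqref{eq.word} with $r$ minimal. We may assume that it is $w$, and that $r\ge1$. Each $\varphi_l$ is non-constant. We check the hypotheses of Lemma \ref{lem.link}.

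An $h$-periodic curve disjoint from all the $\gamma_l$ would be periodic for $w(\bn_i)$, so there is none.

Suppose that $\gamma_a=\gamma_b$ with $a<b$, and that the curves in between are disjoint from $\gamma_a$. If $r$ divides $b-a$, then $\gamma_a$ is a periodic curve of the kind just excluded. Otherwise write $b=b'+qr$ with $a<b'<a+r$. After a cyclic permutation, $w=T_{\gamma_a}^{\varphi}Wh$, where $W$ is the product of the next $r-1$ twists. If $\gamma_a$ is disjoint from the curves of $W$, then
\[
T_{\gamma_a}^{\varphi}Wh=WhT_{h^{-1}\gamma_a}^{\varphi}
\quad\text{is conjugate to}\quad
T_{h^{-1}\gamma_a}^{\varphi}Wh.
\]
Our assumption allows $q$ such moves. They replace $\gamma_a$ by $h^{-q}\gamma_a=\gamma_{b'}$, and this twist can then be merged with the one in position $b'$. That contradicts minimality.

Hence $N$ is hyperbolic. All the filling slopes for $\bn_i$ tend to infinity, so $\vol(w(\bn_i))\to\vol(N)$. Every hyperbolic filling of $N$ has smaller volume than $N$. Both facts are in \cite[Chapters 5 and 6]{Th}.
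\end{proof}

\section{Almost additivity of volume}\label{sec.vol}

For $x,y\in\T$, let $Q=\Hy/\Gamma$ be the quasi-Fuchsian manifold with conformal boundary $x\sqcup\bar y$. Let $\Omega_x$ and $\Omega_y$ be the components of its domain of discontinuity. Write $V(x,y)$ for its renormalized volume, normalized by $V(x,x)=0$, and $D(x,y)$ for the distance between the two boundary components of its convex core. We use the following results.
\begin{enumerate}[(V1)]
\item The function $V$ is smooth and $\Mod$-invariant. Its derivative along a Beltrami differential $\xi$ on $x$ is a constant multiple of ${\rm Re}\int_x\xi\phi$, where $\phi$ is the Schwarzian derivative of the uniformization of $\Omega_x$. It is Lipschitz for $d_\WP$, and it differs from the volume of the convex core by a bounded amount \cite{KS,Sc}.
\item $V(x,y)\ge c\,d_\WP(x,y)-C$, by \cite{Br} and (V1).
\item If $g$ is pseudo-Anosov, then $V(x,g^kx)/k\to\vol(g)$ \cite{BB2,KM}.
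\item $D(x,y)\ge c\,d_\C(\pi(x),\pi(y))-C$ \cite{BB1}.
\end{enumerate}

Without the exponential factor, the following estimate is the boundedness of the derivative of the Bers embedding \cite{TT}. Step 4 of the proof is a form of the $L^2$ decay argument of \cite{HK,BB1}.

\begin{prop}\label{prop.hess}
For tangent vectors $\xi$ at $x$ and $\eta$ at $y$,
\[
|\partial_\xi\partial_\eta V(x,y)|\le Ce^{-D(x,y)/2}\|\xi\|_\WP\|\eta\|_\WP.
\]
\end{prop}

\begin{proof}
Represent $\xi$ and $\eta$ by harmonic Beltrami differentials, lifted to $\Omega_x$ and $\Omega_y$. They are bounded, and their Weil--Petersson norms are their $L^2$ norms on $x$ and $y$. By (V1) and Bers' formula for the variation of the Schwarzian, $\partial_\xi\partial_\eta V$ is a constant multiple of the real part of
\[
\mathcal B:=\int_{(\Omega_x\times\Omega_y)/\Gamma}\frac{\xi(z)\eta(\zeta)}{(z-\zeta)^4}\,|dz|^2|d\zeta|^2 .
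\]
Let $\rho_y$ be the distance to the convex core on the end of $Q$ facing $y$, and zero elsewhere. Put $Z_y:=\{0<\rho_y\le1\}$. Define $\rho_x$ and $Z_x$ in the same way.

\emph{Step 1. Visual extension.} Given $p\in\Hy$ and $\zeta\in\mathbb C$, let $u$ be the unit vector at $p$ pointing to $\zeta$. The visual map identifies $u^\perp$ conformally with the tangent plane at $\zeta$. Let $e\in u^\perp\otimes\mathbb C$ be the unit vector corresponding to a positive multiple of $\partial/\partial\zeta$. It has the form $(f+\sqrt{-1}\,u\times f)/\sqrt2$, with $f$ a real unit vector.

Let $P(p,\zeta)|d\zeta|^2$ be the visual probability measure $\omega_p$. Define $1$-forms with values in the complexified tangent bundle by
\[
K_\zeta(p):=P(p,\zeta)\,e^\flat\otimes e,
\qquad
\Xi_\eta:=\int\eta(\zeta)K_\zeta\,|d\zeta|^2.
\]
Here $e^\flat$, and the pairing $\langle\cdot\wedge\cdot\rangle$ below, use the complex bilinear extension of the metric. The construction is M\"obius equivariant, so $\Xi_\eta$ descends to $Q$. Moreover, $|\Xi_\eta(p)|\le\int|\eta|\,d\omega_p$.

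Move $\zeta$ to $\infty$ in the upper half-space, with coordinates $(z,t)$. Then $K_\zeta$ is a constant multiple of $t\,dz\otimes e_0$, where $e_0=2t\,\partial/\partial\bar z$. We have $\nabla e_0=dz\otimes\partial_t$ and $dt\wedge dz=-\sqrt{-1}*(t\,dz)$. Therefore $d^\nabla K_\zeta=-\sqrt{-1}*K_\zeta$, and $\Xi_\eta$ satisfies the same equation. Any two solutions $\Xi$ and $\Xi'$ of this equation satisfy
\begin{equation}\label{eq.green}
d\langle\Xi\wedge\Xi'\rangle=0,
\qquad
d\langle\Xi\wedge\overline\Xi\rangle=-2\sqrt{-1}\,|\Xi|^2\,d{\rm vol}.
\end{equation}
Also $|\langle\Xi\wedge\Xi'\rangle|\le|\Xi||\Xi'|$ for arbitrary forms.

\emph{Step 2. $\mathcal B$ is a flux.} Consider the closed $2$-form $\langle K_z\wedge K_\zeta\rangle$. Its norm is $O(s^4)$, where $s:=1/\cosh r$ and $r$ is the distance to the geodesic from $z$ to $\zeta$. By equivariance, its flux through a plane orthogonal to that geodesic is $c_0(z-\zeta)^{-4}$ for a constant $c_0$.

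To see that $c_0\ne0$, put the endpoints at $0$ and $\infty$. The form is invariant under rotation about the geodesic, and the product of the two Poisson kernels is a constant times $s^4$. At a point of the plane, the two visual directions have normal components $\pm s$. Up to constant phases, the vectors $e$ and $e'$ are obtained by taking $f$ to be the unit rotational vector in both. Then $e\cdot e'=s^2$, and $e\times e'$ has normal component $\pm\sqrt{-1}\,s$. So the flux density is a non-zero constant times $s^7$.

Put $\chi:=\min\{\rho_x,1\}$. Its lift to $\Hy$ equals $1$ near each $z\in\Omega_x$ and $0$ near each $\zeta\in\Omega_y$. By Stokes' theorem, the integral of $d\chi\wedge\langle K_z\wedge K_\zeta\rangle$ over $\Hy$ is the flux above, up to a fixed sign. The boundary term at distance $r$ from the geodesic is $O(e^{2r}s^4)$ and tends to zero. Unfolding, we obtain
\begin{equation}\label{eq.flux}
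|c_0\mathcal B|=\Big|\int_Qd\chi\wedge\langle\Xi_\xi\wedge\Xi_\eta\rangle\Big|\le\int_{Z_x}|\Xi_\xi||\Xi_\eta|.
\end{equation}
The unfolding converges absolutely, because $\xi$ and $\eta$ are bounded and $d\chi$ has compact support in $Q$.

\emph{Step 3. The collar estimate.} We claim that
\begin{equation}\label{eq.collar}
\int_{Z_y}|\Xi_\eta|^2\le C\|\eta\|_\WP^2,
\qquad
\int_{Z_x}|\Xi_\xi|^2\le C\|\xi\|_\WP^2.
\end{equation}
By symmetry we treat the first. We have $|\Xi_\eta(p)|^2\le\int|\eta|^2d\omega_p$. After unfolding, it is enough to bound $\int_{\widetilde Z_y}P(p,\zeta)\,dp$ by a constant times the hyperbolic area density of $\Omega_y$ at $\zeta$.

Move $\zeta$ to $\infty$, so that the Riemann map from $\{|z|>1\}$ to $\Omega_y$ is $z+O(1/z)$. By Koebe's theorem, the complement $F$ of $\Omega_y$ lies in the disc of radius $2$. We must bound $\int_{\widetilde Z_y}t^2\,d{\rm vol}$, and $\widetilde Z_y$ lies in a fixed bounded Euclidean set.

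Let $p=(z,t)\in\widetilde Z_y$. Since $p$ is within distance $1$ of the convex hull of $F$, we have ${\rm dist}(z,F)\le Ct$. Since $p$ is outside that hull, $\Omega_y$ contains a round disc of visual measure at least $1/2$ from $p$. So the points $z'$ with
\[
|z'-z|\le Ct\quad\text{and}\quad ct\le{\rm dist}(z',F)\le Ct
\]
cover Euclidean area at least $ct^2$. For fixed $z'$, the points $(z,t)$ satisfying these conditions have bounded hyperbolic volume. As $z'$ ranges over a bounded set, Fubini's theorem proves \eqref{eq.collar}.

\emph{Step 4. Decay.} Let $\psi:=\max\{1-\rho_y,0\}\,e^{d/2}$, where $d$ is the distance to the end $\{\rho_y>0\}$. On the end facing $x$ we have $|\Xi_\eta|=O(e^{-2\rho_x})$ and $\psi^2=O(e^{\rho_x})$, while the level sets of $\rho_x$ have area $O(e^{2\rho_x})$. So we may integrate by parts in \eqref{eq.green}. This gives
\[
\int_Q\psi^2|\Xi_\eta|^2\le\int_Q\psi|d\psi||\Xi_\eta|^2\le\frac12\int_Q\psi^2|\Xi_\eta|^2+\int_{Z_y}|\Xi_\eta|^2.
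\]
Since $\psi^2\ge e^{D(x,y)}$ on $Z_x$, we get $\int_{Z_x}|\Xi_\eta|^2\le Ce^{-D(x,y)}\|\eta\|_\WP^2$. Now combine this with \eqref{eq.flux} and \eqref{eq.collar}.
\end{proof}

\begin{cor}\label{cor.add}
There is $a=a(\Su)>0$ with the following property. Let $(p_i)$ be a sequence in $\T$ with $d_\WP(p_i,p_{i+1})\le B$, and put
\[
\Ec_k:=\sum_{i\le k\le j}\exp\big(-a\,d_\C(\pi(p_i),\pi(p_j))\big).
\]
Then, whenever $i\le k\le j$,
\[
|V(p_i,p_j)-V(p_i,p_k)-V(p_k,p_j)|\le C(\Su,B)\,\Ec_k.
\]
\end{cor}

\begin{proof}
Join consecutive points by Weil--Petersson geodesics, which lie in $\T$ \cite{Wo}. Since $V(p_k,p_k)=0$, the expression on the left is, up to sign, the integral of the mixed derivative over the product of the paths from $p_i$ to $p_k$ and from $p_k$ to $p_j$. Apply Proposition \ref{prop.hess} and (V4) to each pair of segments.
\end{proof}

\section{Uniform convergence}\label{sec.conv}

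In this section $U\in\U_m$ moves a point $x$ by at most $B$, in $\TT$ or in $\Pa$. Constants may now depend on $B$, but not otherwise on $U$. Put $o:=\pi(x)$.

\subsection{Distances}

The following lemma is a version of the contraction property of \cite{Be}. Related deviation estimates for a fixed walk are proved in \cite{MS}.

\begin{lemma}\label{lem.morse}
Let $X$ be $\TT$ or $\Pa$, and let $\tau\ge1$. Suppose that $p_0,\dots,p_n\in X$ satisfy $d_X(p_i,p_{i+1})\le B$ and $d_\C(\pi(p_i),\pi(p_j))\ge c|i-j|-\tau$. Then a geodesic from $p_0$ to $p_n$ passes within $C\tau$ of every $p_j$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a geodesic from $\pi(p_0)$ to $\pi(p_n)$. By the Morse lemma, applied after rescaling by $\tau$, it lies within Hausdorff distance $C\tau$ of the points $\pi(p_i)$. For $z\in X$, let $\bar z$ be a closest point of $\sigma$ to $\pi(z)$. Let $q(z)$ be one of the $p_i$ whose projection is within $C\tau$ of $\bar z$, and put $\rho(z):=d_X(z,q(z))$. Then
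\begin{equation}\label{eq.q}
d_X(q(z),q(z'))\le C\big(d_\C(\bar z,\bar z')+\tau\big)\le C\big(d_X(z,z')+\tau\big).
\end{equation}
We claim that there are constants $C_1$ and $C_2$ such that
\begin{equation}\label{eq.contr}
d_\C(\bar z,\bar z')\ge C_1\tau\quad\Longrightarrow\quad\rho(z)\le C_2\big(d_X(z,z')+\tau\big).
\end{equation}
Indeed, for large $C_1$ the geodesics $[\pi(z),\pi(q(z))]$ and $[\pi(z'),\pi(q(z'))]$ are more than $2E+1$ apart. By (H2), for each $Y\ne\Su$ one of $d_Y(z,q(z))$ and $d_Y(z',q(z'))$ is at most $E$. In either case
\[
d_Y(z,q(z))\le d_Y(z,z')+d_Y(q(z),q(z'))+E.
\]
Also $d_\Su(z,q(z))\le d_\Su(z,z')+C\tau$, since $[\pi(z),\pi(z')]$ passes near $\bar z$. The claim follows from (H1) and \eqref{eq.q}.

Now subdivide a geodesic from $p_0$ to $p_n$ into steps of length $\tau$, the last possibly shorter. Let $R$ be a large constant, so that $\rho\le R\tau$ at both endpoints. Consider a maximal run of subdivision points with $\rho>R\tau$, together with its two neighbors. Let $\Lambda$ be the length of this segment. By \eqref{eq.contr}, the point $\bar z$ moves by at most $C\tau+C\Lambda/R$ along it. Hence \eqref{eq.q} gives $\Lambda\le2R\tau+C\tau+C\Lambda/R$, and so $\Lambda\le5R\tau$ if $R$ is large.

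Thus $\rho\le C\tau$ along the whole geodesic. Since $\bar z$ sweeps out $\sigma$ with bounded jumps, the lemma follows.
\end{proof}

\begin{prop}\label{prop.convd}
For $X=\TT$ or $\Pa$ and all $n\ge2$,
\[
|\E d_X(x,w_nx)-n\ell_X(U)|\le C\log n.
\]
\end{prop}

\begin{proof}
Put $a_n:=\E d_X(x,w_nx)$. By Lemma \ref{lem.ac}, the path $(w_ix)_{i\le2n}$ satisfies the hypothesis of Lemma \ref{lem.morse} with $\tau=C\log n$, outside an event of probability $1/n$. Hence $2a_n-C\log n\le a_{2n}\le2a_n$. Sum these inequalities over the scales $2^kn$.
\end{proof}

\subsection{Volumes}

\begin{prop}\label{prop.conv}
Suppose that $U\in\U_m$ moves $x\in\T$ by at most $B$ in the Weil--Petersson metric. The almost sure limit $v(U)$ exists, and $v(U)\ge c(\Su)\,\ell_{\TT}(U)$. Moreover, the following hold for $n\ge n_0(\Su,m,B)$.
\begin{enumerate}[(i)]
\item We have $\vol(w_n)\le Cn$, and $w_n$ is pseudo-Anosov with probability at least $1-n^{-3}$.
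\item $|\E\vol(w_n)-nv(U)|\le C$.
\item If $g\in U$ is pseudo-Anosov, $q\ge1$ and $n\ge n_1(\Su,m,B,q)$, then
\[
|\E\vol(g^qw_{n-q})-q\vol(g)-(n-q)v(U)|\le C,
\]
where $C$ does not depend on $q$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $V(g):=V(x,gx)$. By (V1) and (V3), both $|V(w)|$ and $\vol(w)$ are at most $Cn$ for each word $w$ of length $n$. Lemma \ref{lem.ac} gives
\begin{equation}\label{eq.exp}
\E\exp\big(-a\,d_\C(y,w_sz)\big)\le Ce^{-cs}\qquad\text{for all }y,z\in\C.
\end{equation}
So, along the two-sided random path $p_i=w_ix$, the stationary sequence $\Ec_k$ of Corollary \ref{cor.add} has mean at most $C$. It follows that $\E V(w_n)$ is additive in $n$ up to an error $C$. Hence there is a number $v$ with $|\E V(w_n)-nv|\le C$. By (V2), $v\ge c(\Su)\ell_{\TT}(U)$.

Cut the path into blocks of length $K$, and apply the ergodic theorem to the blocks and to the errors $\Ec_{jK}$. Almost surely, every limit point of $V(w_n)/n$ is within $C/K$ of $v$. Thus $V(w_n)/n\to v$.

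Call a word $w$ of length $n$ regular if each of its cyclic subwords $w'$ of length between $\log^2n$ and $n$ satisfies $d_\C(o,w'o)\ge c|w'|$. By Lemma \ref{lem.ac}, $w_n$ is regular with probability at least $1-n^{-3}$ for large $n$. For regular $w$, consider the bi-infinite path $(p_i)$ obtained by repeating $w$. Rescale by $\log^2n$ and apply the local-to-global principle for quasi-geodesics. For large $n$ we get, for all $i$ and $j$,
\[
d_\C(\pi(p_i),\pi(p_j))\ge c|i-j|-C\log^2n.
\]
In particular $w$ is pseudo-Anosov, which proves (i). For this periodic path $\Ec_0\le C\log^4n$, and the terms with $j-i>n$ contribute at most $C$. Corollary \ref{cor.add} gives $|V(w^k)-kV(w)|\le Ck\Ec_0$. So (V3) yields
\begin{equation}\label{eq.close}
|\vol(w)-V(w)|\le C\Ec_0.
\end{equation}
By the Borel--Cantelli lemma, $\vol(w_n)/n\to v$ almost surely. A cyclic subword of $w_n$ of length $s\le n$ has law $\mu_U^{*s}$. So the terms of $\Ec_0$ with $j-i\le n$ have total mean at most $C$, by \eqref{eq.exp}. This proves (ii).

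For (iii), take $n\ge2q$ and $w=g^qw_{n-q}$. This word is irregular with probability at most $m^qn^{-3}$, so for large $n$ the irregular words contribute at most $1$ to our estimates. Consider a cyclic subword $w'$ with $k$ letters from the block $g^q$ and $s$ random letters, where $k+s\le n$. We claim that
\[
\E\exp\big(-a\,d_\C(o,w'o)\big)\le Ce^{-c(k+s)}.
\]
Let $\e>0$ be a small constant. If $s\ge\e k$, then $w'$ contains a run of at least $s/2$ random letters. Condition on the other letters and use \eqref{eq.exp}. If $s<\e k$, the letters from the block are consecutive in $w'$. Since $g$ has translation length at least $c$, we get $d_\C(o,w'o)\ge ck-Cs\ge ck/2$. This proves the claim.

Thus $\Ec_0+\Ec_q$, restricted to regular words, has mean at most $C$. By \eqref{eq.close} and Corollary \ref{cor.add},
\[
\E\vol(w)=V(g^q)+\E V(w_{n-q})+O(1).
\]
Finally, the path $(g^ix)$ has $\Ec_0\le C$, so $V(g^q)=q\vol(g)+O(1)$.
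\end{proof}

\section{Main results: well-ordering of the spectra}\label{sec.main}

A {\bf family} is a tuple $(u_1,\dots,u_s)$ of $\Z^k$-words, with $s\le m$. A parameter $\bn\in\Z^k$ is {\bf admissible} if the elements $u_l(\bn)$ are distinct and form a set $U(\bn)\in\U_m$. All the sets $U(\bn)$ move a fixed point by a bounded amount, so the estimates of Section \ref{sec.conv} are uniform over the family. A word $w$ in $s$ letters defines a $\Z^k$-word $w(\bn)$. For admissible $\bn$, evaluating a uniformly random word of length $n$ gives the $n$-th step of the walk driven by $U(\bn)$.

Let $\Phi$ be one of the functions $v$, $\ell_{\TT}$ and $\ell_\Pa$. Write $\Phi(\bn)$ for $\Phi(U(\bn))$. For an affine lattice $A\subset\Z^k$, let $\Phi(A)$ be the set of values at admissible points of $A$. It is a bounded set.

\subsection{Well-ordering}

\begin{prop}\label{prop.sup}
If a sequence of admissible parameters $\bn_i$ is generic in $A$, then $\Phi(\bn_i)\to\sup\Phi(A)$.
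\end{prop}

\begin{proof}
Let $G(g)$ be $\vol(g)$ or $d_X(x,gx)$, according to the choice of $\Phi$. By Propositions \ref{prop.convd} and \ref{prop.conv},
\[
|\E G(w_n(\bn))-n\Phi(\bn)|\le C\log n
\]
for all large $n$, uniformly in the admissible parameter $\bn$. Pass to a subsequence along which $\Phi(\bn_i)$ tends to its lower limit. By a diagonal argument we may also assume that, for each word $w$, the element $w(\bn_i)$ is either eventually pseudo-Anosov or eventually not.

Let $\bj\in A$ be admissible. By Propositions \ref{prop.dist} and \ref{prop.fill}, we have $G(w(\bj))\le\lim_iG(w(\bn_i))$ for every word $w$, except, in the case of volume, for the words that are eventually not pseudo-Anosov. These make up a proportion at most $n^{-3}$ of the words of length $n$, and for each of them $G(w(\bj))\le Cn$. Averaging, we obtain
\[
n\Phi(\bj)\le n\lim_i\Phi(\bn_i)+C\log n.
\]
Divide by $n$ and let $n\to\infty$.
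\end{proof}

\begin{thm}\label{thm.wo}
For $\Phi=v$, $\ell_{\TT}$ or $\ell_\Pa$, the set $\{\Phi(U):U\in\U_m\}$ is a well-ordered subset of $(0,\infty)$, of order type at most $\omega^\omega$.
\end{thm}

\begin{proof}
We use the standard fact that a finite union of well-ordered subsets of $\R$, each of type less than $\omega^d$, is well ordered of type less than $\omega^d$.

Fix a family. We show by induction on $d=\dim A$ that $\Phi(A)$ is well ordered of type less than $\omega^{d+1}$. This is clear for $d=0$. Let $d\ge1$ and $t<\sup\Phi(A)$. By Proposition \ref{prop.sup}, the admissible $\bn\in A$ with $\Phi(\bn)\le t$ include no generic sequence. They therefore lie in finitely many affine lattices of smaller dimension. Otherwise we could enumerate those lattices and choose $\bn_i$ outside the first $i$ of them, which would give a generic sequence. So $\Phi(A)\cap(0,t]$ is well ordered of type less than $\omega^d$. It follows that $\Phi(A)$ is well ordered of type at most $\omega^d+1$.

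By Theorem \ref{thm.ineq} and Proposition \ref{prop.conv}, we have $\Phi(U)\ge c$ and $L_\Pa(U)\le C\Phi(U)$. Thus a set with $\Phi(U)\le R$ is conjugate to one that moves a fixed vertex of $\Pa$ by at most $C(R+1)$. By Lemma \ref{lem.sets}(i), all these conjugates belong to finitely many families. As $\Phi$ is invariant under conjugation, every bounded part of the spectrum is well ordered of type less than $\omega^\omega$.
\end{proof}

\subsection{The order type of the volume spectrum}

The next lemma shows that a loss of volume in a single generator is visible in the rate.

\begin{lemma}\label{lem.strict}
Let $\bn_i$ and $\bn_i'$ be admissible points of $A$, with $\bn_i$ generic in $A$. Suppose that $u_1$ is pseudo-Anosov at all these points, and that
\[
\limsup_i\vol(u_1(\bn_i'))<\lim_i\vol(u_1(\bn_i)).
\]
Then $\limsup_iv(\bn_i')<\lim_iv(\bn_i)$.
\end{lemma}

\begin{proof}
If not, then by Proposition \ref{prop.sup} we may pass to a subsequence along which $v(\bn_i')$ and $v(\bn_i)$ have the same limit. We may assume that
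\[
\Delta(w):=\lim_i\big(\vol(w(\bn_i))-\vol(w(\bn_i'))\big)
\]
exists for every word $w$. We may also assume that each $w(\bn_i)$ is eventually pseudo-Anosov or eventually not.

The function $\Delta$ is invariant under cyclic permutation, and $\Delta(u_1)>0$. On words of length $n$ we have $|\Delta|\le Cn$. By Propositions \ref{prop.fill} and \ref{prop.conv}(i), $\Delta\ge0$ outside a proportion $n^{-3}$ of these words. Parts (ii) and (iii) of Proposition \ref{prop.conv} give, for each $q$ and all large $n$,
\[
\E\Delta(w_n)\le C,\qquad \E\Delta(u_1^qw_{n-q})\ge q\Delta(u_1)-C,
\]
with $C$ independent of $q$.

Take $n$ divisible by $q$ and cut $w_n$ into blocks of length $q$. Let $H$ count the blocks equal to the word $u_1^q$. By cyclic invariance,
\[
\E\Delta(u_1^qw_{n-q})=\frac{\E[H\Delta(w_n)]}{\E H}.
\]
The variable $H$ is binomial. It satisfies $H\le m^q\E H$, and for fixed $q$ the event $H>2\E H$ has probability exponentially small in $n$. So the right side is at most $2\E\Delta(w_n)+o(1)$ as $n\to\infty$. Hence $q\Delta(u_1)\le3C$ for all $q$, a contradiction.
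\end{proof}

\begin{thm}\label{thm.type}
For $m\ge4$, the set $\{v(U):U\in\U_m\}$ has order type $\omega^\omega$.
\end{thm}

\begin{proof}
It remains to find a subset of type $\omega^k$ for every even $k$. Let $\alpha$ and $\beta$ be two curves that fill $\Su$, and put
\[
u_1(\bn):=T_\alpha^{n_1}T_\beta^{-n_2}\cdots T_\alpha^{n_{k-1}}T_\beta^{-n_k},
\qquad
U(\bn):=\{u_1(\bn)^{\pm1},T_\alpha^{\pm1}\}.
\]
When all $n_l$ are positive, $u_1(\bn)$ is pseudo-Anosov \cite{Pe}. The group $\langle U(\bn)\rangle$ also contains a Dehn twist, so it is not virtually cyclic. Thus these parameters are admissible.

By Lemma \ref{lem.link}, the link exterior $N$ associated with $u_1$ is hyperbolic. By hyperbolic Dehn filling \cite{Th}, there is $n_*\ge1$ such that every partial filling of $N$ with parameters $n_l\ge n_*$ is hyperbolic. The volume depends continuously on these parameters, where $n_l=\infty$ means that the cusp is left unfilled. It strictly decreases each time a cusp is filled.

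Let $\ba=(n_1,\dots,n_r)$ have entries at least $n_*$, where $0\le r\le k$. Let $A(\ba)$ be the affine lattice with these first $r$ coordinates, and put $v(\ba):=\sup v(A(\ba))$. The sequence $(\ba,i,i^2,\dots,i^{k-r})$ is generic in $A(\ba)$. Along it, $v$ tends to $v(\ba)$, and $\vol(u_1)$ tends to the volume of the partial filling $N(\ba)$. For $r<k$, Lemma \ref{lem.strict} therefore gives
\[
v(\ba,n)<v(\ba)\qquad\text{for all }n\ge n_*.
\]
The same generic sequence shows that $v(\ba,n)\to v(\ba)$ as $n\to\infty$.

By downward induction on $r$, every interval $(v(\ba)-\e,v(\ba)]$ contains a subset of the spectrum of order type $\omega^{k-r}$. For $r=k$ this is the point $v(\ba)$ itself. For $r<k$, take a strictly increasing subsequence of $v(\ba,n)$, and apply the inductive hypothesis in the intervals between its consecutive terms. The case $r=0$ gives a subset of type $\omega^k$.
\end{proof}

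\begin{question}\label{q}
Is the drift spectrum of the curve graph well ordered? Do the drift spectra of $\TT$ and $\Pa$ have order type exactly $\omega^\omega$?
\end{question}

For the curve graph, sets of bounded displacement involve arbitrary mapping classes of proper subsurfaces, and not only Dehn twists. The finite-dimensional parametrization of Lemma \ref{lem.sets} is then unavailable.

\begin{thebibliography}{LMST}
\small
\bibitem[AY]{AY} P. Arnoux and J.-C. Yoccoz, Construction de diff\'eomorphismes pseudo-Anosov, \emph{C. R. Acad. Sci. Paris} 292 (1981).
\bibitem[AGG]{AGG} A. Azemar, V. Gadre, S. Gou\"ezel, T. Haettel, P. Lessa and C. Uyanik, Random walk speed is a proper function on Teichm\"uller space, arXiv:2212.06581.
\bibitem[Be]{Be} J. Behrstock, Asymptotic geometry of the mapping class group and Teichm\"uller space, \emph{Geom. Topol.} 10 (2006).
\bibitem[BHS]{BHS} J. Behrstock, M. Hagen and A. Sisto, Hierarchically hyperbolic spaces I, \emph{Geom. Topol.} 21 (2017); II, \emph{Pacific J. Math.} 299 (2019).
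\bibitem[Br]{Br} J. Brock, The Weil--Petersson metric and volumes of 3-dimensional hyperbolic convex cores, \emph{J. Amer. Math. Soc.} 16 (2003).
\bibitem[BB1]{BB1} J. Brock and K. Bromberg, Geometric inflexibility and 3-manifolds that fiber over the circle, \emph{J. Topol.} 4 (2011).
\bibitem[BB2]{BB2} J. Brock and K. Bromberg, Inflexibility, Weil--Petersson distance, and volumes of fibered 3-manifolds, \emph{Math. Res. Lett.} 23 (2016).
\bibitem[CRY]{CRY} T. Cremaschi, J. A. Rodr\'iguez-Migueles and A. Yarmola, On volumes and filling collections of multicurves, arXiv:1911.02732.
\bibitem[Du]{Du} M. Durham, The augmented marking complex of a surface, \emph{J. Lond. Math. Soc.} 94 (2016).
\bibitem[FS]{FS} K. Fujiwara and Z. Sela, The rates of growth in a hyperbolic group, \emph{Invent. Math.} 233 (2023).
\bibitem[FT]{FT} K. Fujiwara and R. Tanaka, Drift and joint minimal displacement for groups acting on hyperbolic spaces, arXiv:2610.19787.
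\bibitem[G]{G} S. Gou\"ezel, Exponential bounds for random walks on hyperbolic spaces without moment conditions, \emph{Tunis. J. Math.} 4 (2022).
\bibitem[HKK]{HKK} S. Hirose, E. Kalfagianni and E. Kin, Volumes of fibered 2-fold branched covers of 3-manifolds, arXiv:2208.02977.
\bibitem[HK]{HK} C. Hodgson and S. Kerckhoff, Rigidity of hyperbolic cone-manifolds and hyperbolic Dehn surgery, \emph{J. Differential Geom.} 48 (1998).
\bibitem[I]{I} N. V. Ivanov, Coefficients of expansion of pseudo-Anosov homeomorphisms, \emph{Zap. Nauchn. Sem. LOMI} 167 (1988).
\bibitem[Ko]{Ko} T. Koberda, Right-angled Artin groups and a generalized isomorphism problem for finitely generated subgroups of mapping class groups, \emph{Geom. Funct. Anal.} 22 (2012).
\bibitem[KM]{KM} S. Kojima and G. McShane, Normalized entropy versus volume for pseudo-Anosovs, \emph{Geom. Topol.} 22 (2018).
\bibitem[KS]{KS} K. Krasnov and J.-M. Schlenker, On the renormalized volume of hyperbolic 3-manifolds, \emph{Comm. Math. Phys.} 279 (2008).
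\bibitem[LMST]{LMST} C. Leininger, Y. Minsky, J. Souto and S. Taylor, Weil--Petersson translation length and manifolds with many fibered fillings, arXiv:1910.01169.
\bibitem[MM1]{MM1} H. Masur and Y. Minsky, Geometry of the complex of curves I, \emph{Invent. Math.} 138 (1999).
\bibitem[MM2]{MM2} H. Masur and Y. Minsky, Geometry of the complex of curves II, \emph{Geom. Funct. Anal.} 10 (2000).
\bibitem[MS]{MS} P. Mathieu and A. Sisto, Deviation inequalities for random walks, \emph{Duke Math. J.} 169 (2020).
\bibitem[Mc]{Mc} C. McMullen, \emph{Renormalization and 3-manifolds which fiber over the circle}, Princeton University Press, 1996.
\bibitem[Pe]{Pe} R. Penner, A construction of pseudo-Anosov homeomorphisms, \emph{Trans. Amer. Math. Soc.} 310 (1988).
\bibitem[Ra]{Ra} K. Rafi, A combinatorial model for the Teichm\"uller metric, \emph{Geom. Funct. Anal.} 17 (2007).
\bibitem[Sc]{Sc} J.-M. Schlenker, The renormalized volume and the volume of the convex core of quasifuchsian manifolds, \emph{Math. Res. Lett.} 20 (2013).
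\bibitem[St]{St} J. Stallings, Constructions of fibred knots and links, \emph{Proc. Sympos. Pure Math.} 32, Part 2 (1978).
\bibitem[TT]{TT} L. Takhtajan and L.-P. Teo, Weil--Petersson metric on the universal Teichm\"uller space, \emph{Mem. Amer. Math. Soc.} 183 (2006).
\bibitem[Th]{Th} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.
\bibitem[V]{V} G. Viaggi, Volumes of random 3-manifolds, \emph{J. Topol.} 14 (2021).
\bibitem[Wa]{Wa} F. Waldhausen, On irreducible 3-manifolds which are sufficiently large, \emph{Ann. of Math.} 87 (1968).
\bibitem[Wo]{Wo} S. Wolpert, Geometry of the Weil--Petersson completion of Teichm\"uller space, \emph{Surveys in Differential Geometry} VIII (2003).
\end{thebibliography}

\end{document}
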